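\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{main}{Main theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bK{\mathbb K}\def\bN{\mathbb N}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bk{\Bbbk}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cX{\mathcal X}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fl{\mathfrak l}
\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fv{\mathfrak v}\def\fw{\mathfrak w}
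\def\fU{\mathfrak U}
\def\ph{\varphi}\def\eps{\varepsilon}\def\lan{\langle}\def\ran{\rangle}
\def\de{\partial}\def\inv{^{-1}}

\begin{document}

\title[Schwartz extensions of spherical transforms]
{Gelfand pairs of polynomial growth\\ and Schwartz extensions of spherical transforms\\ via a Markov inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gelfand pair $(G,K)$ of polynomial growth has {\it property (S)} if the spherical transform identifies the bi-$K$-invariant Schwartz functions on $G$ with the restrictions of Schwartz functions on $\bR^d$ to the embedded Gelfand spectrum. Fischer, Ricci and Yakimova conjectured this for all nilpotent pairs and proved it under two additional hypotheses.

We prove property (S) for every Gelfand pair in which $G$ is a Lie group of polynomial growth and $G/K$ is connected. This includes all nilpotent Gelfand pairs and all connected strong Gelfand pairs of polynomial growth. The proof uses no classification. It rests on a Markov inequality for certain infinite unions of semialgebraic sets.
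\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation}

The Fourier transform preserves the Schwartz space of $\bR^n$. This paper is about the analogous statement for the spherical transform $\cG$ of a Gelfand pair $(G,K)$, where $G$ is a Lie group of polynomial growth and $G/K$ is connected.

Fix symmetric generators $\cD=(D_1,\dots,D_d)$ of the algebra $\bD(G/K)$ of invariant differential operators. The eigenvalues of the bounded spherical functions under $\cD$ fill a closed set $\Sigma_\cD\subset\bR^d$, on which spherical transforms are defined. {\it Property (S)} says that $\cG$ is an isomorphism from $\cS(K\backslash G/K)$ onto the space $\cS(\Sigma_\cD)$ of restrictions of Schwartz functions on $\bR^d$.

The most studied case is that of a {\it nilpotent Gelfand pair} $(N,K)$, where $G=K\ltimes N$ with $N$ nilpotent and simply connected. The main theorem of \cite{FRY} gives property (S) for such a pair under two assumptions:
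\begin{enumerate}
\item[(i)] all its quotient pairs $(N_t,K_t)$ have property (S);
\item[(ii)] it satisfies a Hadamard-type condition, called hypothesis (H).
\end{enumerate}
We remove both assumptions, and also the restriction to nilpotent pairs.

\begin{main}[Theorem \ref{thm_main}]
Property {\rm(S)} holds for every Gelfand pair $(G,K)$ such that $G$ is a Lie group of polynomial growth and $G/K$ is connected.
\end{main}

The proof has three ingredients.
\begin{itemize}
\item On bounded parts of the spectrum, the transform of a compactly supported function is approximated exponentially fast by polynomials, in a quantitative way.
\item After lifting to a free two-step group, the eigenvalues are polynomials, with algebraic coefficients, in some real and some integer parameters.
\item On a set parametrised in this way, a polynomial of degree $n$ which is bounded by 1 agrees with a smooth function whose $C^k$-norm is at most a power of $n$.
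\end{itemize}
The last statement is the Markov inequality of the title. The sets in question have infinitely many sheets, and arbitrarily many of them may meet at one point. Fefferman's finiteness principle lets us deal with a bounded number of sheets at a time, and the integrality of the parameters keeps these polynomially far from degenerating.

\subsection{The state of the art about property (S)}

The inclusion $\cS(\Sigma_\cD)\subseteq\cG\big(\cS(K\backslash G/K)\big)$ is a multiplier theorem of Hulanicki type and is known \cite{ADR2,Mar,ADR3}. What has to be proved is the existence of Schwartz extensions.

For nilpotent pairs this was conjectured in \cite{FR,FRY1}. It was proved for abelian and Heisenberg groups in \cite{ADR1,ADR2}, for rank-one actions on the centre in \cite{FR,FRY1}, and for six families of higher rank in \cite{FRY}. The widest result known to us is in the preprint \cite{FRY3}, which uses Vinberg's classification to treat all pairs with $\fn/[\fn,\fn]$ irreducible under $K$.

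Astengo, Di Blasio and Ricci \cite{ADR3} posed the problem for general pairs of polynomial growth. They solved it for compact pairs, and reduced strong pairs $(K\ltimes H,K)$ with $K$ abelian to the underlying ordinary pairs. Later they treated the strong Gelfand pairs $({\rm U}_2\ltimes\bC^2,{\rm U}_2)$ in \cite{ADR4} and $({\rm SO}_n\ltimes\bR^n,{\rm SO}_n)$, $n=3,4$, in \cite{ADR5}.

Our method differs from the bootstrapping used in those papers, and takes several ideas from other fields. The passage from rapid polynomial approximation to smooth extension through a Markov inequality is due to Paw\l ucki and Ple\'sniak \cite{PP}. The finiteness principle, conjectured by Brudnyi and Shvartsman, is Fefferman's theorem \cite{Fe}. That uniform Chevalley estimates govern the passage from $C^k$- to $C^\infty$-extensions is known from the work of Bierstone, Milman and Paw\l ucki on subanalytic sets, see \cite{BM}. We obtain such an estimate by the ultraproduct method of \cite{BDLD}. Polynomial dependence of eigenvalues on highest weights is a familiar feature of multiplicity-free spaces \cite{Kn}.

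\subsection{Plan of the paper}

Section \ref{sec_gen} fixes the notation and reduces property (S) to an estimate, called (E), for compactly supported measures. Section \ref{sec_markov} proves the Markov inequality and involves no group theory. In Section \ref{sec_semi} we establish (E) for $G=L\ltimes N$ with $L$ compact. Section \ref{sec_red} reduces the general case to this one and concludes the proof. Section \ref{sec_app} records the consequences for nilpotent and strong pairs.

\section{Generalities on Gelfand pairs and property (S)}\label{sec_gen}

We first collect the known facts that we use, referring to \cite[Sections 2--5]{ADR3} and \cite{W}, and then introduce the estimate (E).

\subsection{Definitions and notation}

Throughout, $G$ is a Lie group of polynomial growth, $K$ is a compact subgroup, and $G/K$ is connected, with base point $o$. We write $|x|$ for the distance from $o$ to $x\in G/K$ (or to $x\cdot o$, if $x\in G$) in an invariant Riemannian metric. The choice of the metric is immaterial.

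The pair $(G,K)$ is a Gelfand pair if and only if $\bD(G/K)$ is commutative. In this case the $K$-fixed vectors of an irreducible unitary representation of $G$ form a space of dimension at most one. Spherical functions are the $K$-invariant joint eigenfunctions of $\bD(G/K)$ with value 1 at $o$. Joint eigenfunctions are real-analytic, and the Taylor series at $o$ of a $K$-invariant function $f$ is determined by the numbers $Df(o)$, $D\in\bD(G/K)$. So a spherical function is determined by its eigenvalues.

Bounded spherical functions are positive definite \cite[Lemma 4.1]{ADR3}. Their tuples of eigenvalues under $\cD$ form a closed set $\Sigma=\Sigma_\cD\subset\bR^d$, and $\ph_\xi$ denotes the one corresponding to $\xi\in\Sigma$. The spherical transform
$$
\cG F(\xi)=\int_GF(x)\ph_\xi(x\inv)\,dx
$$
is injective on $L^1(K\backslash G/K)$. The space $\cS(K\backslash G/K)$ consists of the smooth bi-$K$-invariant functions whose left-invariant derivatives of all orders decay faster than any power of $|x|$. On it, $\cG(D_jF)=\xi_j\cG F$. For a nilpotent pair this space is $\cS(N)^K$.

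For $Z\subset\bR^d$ closed, $\cS(Z)$ is the Fr\'echet space of restrictions to $Z$ of Schwartz functions, with the norms
$$
\|f\|_{k,Z}=\inf\big\{\|g\|_k:g\in\cS(\bR^d),\ g_{|Z}=f\big\},
$$
where $\|g\|_k=\max_{|\alpha|\le k}\sup_\xi(1+|\xi|)^k|\de^\alpha g(\xi)|$. We set $Z(R)=\{\xi\in Z:|\xi|\le R\}$. The known half of property (S) is the following \cite[Prop.~4.2.1]{Mar}, \cite[Section 5]{ADR3} (see Remark \ref{rem_disc} if $G$ is disconnected):
\begin{equation}\label{hul}
\cG\inv\text{ maps }\cS(\Sigma)\text{ continuously into }\cS(K\backslash G/K).
\end{equation}

The large parameters $R$ and $n$ are always at least 2, so multiplicative constants can be absorbed in their powers. Constants $C$ and exponents $M$ may change from line to line. If $T$ is a polynomial map which sends $Z(R)$ into a closed set $Z'$, a cut-off at scale $R$ gives
\begin{equation}\label{comp}
\|f\circ T\|_{k,Z(R)}\le R^M\|f\|_{k,Z'},\qquad M=M(k,T).
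\end{equation}
Finally, $\bN=\{0,1,\dots\}$ and $\bk$ is the field of real algebraic numbers.

\subsection{The estimate (E)}

For a complex Borel measure $\mu$ on $G/K$, put $\hat\mu(\xi)=\int\ph_\xi\,d\mu$.

\begin{definition}
A Gelfand pair satisfies {\rm(E)} if for every $k$ there is $M$ with the following property. Whenever $R\ge2$ and $\mu$ is supported in $\{|x|\le R\}$, the restriction of $\hat\mu$ to $\Sigma(R)$ belongs to $\cS(\Sigma(R))$ and
$$
\|\hat\mu\|_{k,\Sigma(R)}\le R^M\|\mu\|.
$$
\end{definition}

By \eqref{comp}, this does not depend on $\cD$.

\begin{proposition}\label{ES}
The estimate {\rm(E)} implies property {\rm(S)}.
\end{proposition}

\begin{proof}
Let $(\psi_i)_{i\ge0}$ be a standard dyadic partition of unity on $\bR^d$, with $\psi_i$ supported where $|\xi|\le2^{i+1}$ and, if $i\ge1$, $|\xi|\ge2^{i-1}$. For $F\in\cS(K\backslash G/K)$ we have $\cG F=\sum_{j\ge0}\hat\mu_j$, where $\mu_j$ is the image in $G/K$ of the measure $F(x\inv)\,dx$ restricted to $\{2^j\le1+|x|<2^{j+1}\}$. By (E) with $R=2^{i+j+1}$,
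$$
\|\psi_i\hat\mu_j\|_{k,\Sigma}\le C2^{(i+j)M}\|\mu_j\|.
$$
This is summable in $j$ for every $k$. Hence $\psi_i\cG F\in\cS(\Sigma)$, with $k$-th norm at most $C2^{iM}\|(1+|x|)^MF\|_1$. Apply this to $D^lF$, where $D=1+\sum D_j^2$, and multiply by $(1+|\xi|^2)^{-l}$, cut off near the support of $\psi_i$. We obtain
$$
\|\psi_i\cG F\|_{k,\Sigma}\le C_l\,2^{i(M-2l)}\big\|(1+|x|)^MD^lF\big\|_1 .
$$
For each $k$ we take $2l>M$ and sum over $i$. Thus $\cG$ maps $\cS(K\backslash G/K)$ continuously into $\cS(\Sigma)$. Together with \eqref{hul}, this is property (S).
\end{proof}

\section{A Markov inequality on polynomial images of fans}\label{sec_markov}

Let $\eps_1,\dots,\eps_b$ be squares of monic monomials in $x\in\bR^a$, the constant 1 being allowed. We call
$$
\Gamma=\big\{(x,y)\in\bR^a\times[0,\infty)^b:\ y_j\in\eps_j(x)\bN\ \text{ whenever }\eps_j(x)\ne0\big\}
$$
a {\it fan}. It is closed, and the subset $\Gamma^\circ$ where no $\eps_j$ vanishes is dense in it.

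\begin{definition}\label{def_adm}
A set $Z\subset\bR^d$ is {\rm admissible} if there are finitely many fans $\Gamma_i$, polynomial maps $Q_i$ with coefficients in $\bk$, and $c\ge1$, such that $Z=\bigcup_iQ_i(\Gamma_i)$ and every $\xi\in Z$ equals $Q_i(z)$ for some $i$ and some $z\in\Gamma_i$ with $|z|\le(2+|\xi|)^c$.
\end{definition}

The last condition implies that $Z$ is closed. The aim of this section is the following inequality.

\begin{theorem}\label{markov}
Let $Z$ be admissible. There is $c_0\ge1$ and, for every $k$, there is $M$ such that
$$
\|p\|_{k,Z(R)}\le n^M\sup_{Z(R^{c_0})}|p|
$$
whenever $2\le R\le n$ and $p$ is a polynomial of degree at most $n$.
\end{theorem}

Sections \ref{sub_div} and \ref{sub_int} give the estimate on subsets of bounded cardinality, which yields extensions of finite smoothness. Section \ref{sub_chev} allows us to replace these by $C^\infty$-extensions.

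\subsection{Division with integer parameters}\label{sub_div}

We use the Tarski--Seidenberg theorem freely \cite{BCR}. Since each real algebraic number is definable over $\bQ$, a semialgebraic set defined over $\bk$ can be described by sign conditions on polynomials with integer coefficients.

\begin{lemma}\label{liouville}
Let $\eta$ be a positive function on a subset of $\bR^h$, whose graph is semialgebraic and defined over $\bk$. There is $M$ such that $\eta(t)\ge(2+|t|)^{-M}$ at all integer points $t$ of its domain.
\end{lemma}

\begin{proof}
Describe the graph by sign conditions on finitely many integer polynomials $P_i(t,y)$. Its fibre over $t$ is a single point, so $\eta(t)$ is a root of some $P_i(t,\cdot)\not\equiv0$. A nonzero root of a nonzero polynomial with integer coefficients bounded by $B$ has modulus at least $1/(1+B)$.
\end{proof}

\begin{lemma}\label{division}
Let $\Delta_1,\dots,\Delta_q$ be polynomials in $(t,w)\in\bR^h\times\bC^e$ with coefficients in $\bk$. There is $M$ such that
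$$
|g(w)|\le n^M\max_\beta|\Delta_\beta(t,w)|\sup_{|w'-w|\le1/n}|g(w')|
$$
for all integers $n\ge2$, all $t\in\bZ^h$ and $w\in\bC^e$ with $|t|,|w|\le n$, and all complex polynomials $g$ in the ideal generated by the $\Delta_\beta(t,\cdot)$.
\end{lemma}

\begin{proof}
We may assume that $e\ge1$, by adding a variable, and that the maximum is nonzero and attained at $\beta=1$. For any real $t$ with $\Delta_1(t,\cdot)\not\equiv0$, let $B_t\subset\bC^e\times\bC^{q-1}$ be the closure of the graph of $(\Delta_\beta/\Delta_1)_{\beta\ge2}$. It is an irreducible algebraic variety of dimension $e$. For $v\in B_t$, $\rho>0$ and a complex linear subspace $U$ of codimension at most $e-1$, put
$$
Y(v,U,\rho)=\{v'\in B_t:\ v'-v\in U,\ |v'-v|=\rho\}.
$$
All irreducible components of $B_t\cap(v+U)$ have positive dimension. By the maximum principle, every polynomial $f$ satisfies
\begin{equation}\label{maxp}
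|f(v)|\le\max_{Y(v,U,\rho)}|f|.
\end{equation}

Let $\eta(t,n)$ be the supremum of the numbers $\eta\in[0,1]$ such that, for every $v\in B_t$ with $|v|\le n+q$, there are $U$ and $\rho\in(0,1/n]$ with $|\Delta_1|\ge\eta$ on $Y(v,U,\rho)$. This function is semialgebraic and defined over $\bk$.

We claim that it is positive. The set $B_t\cap\{\Delta_1=0\}$ has dimension at most $e-1$. Given $v$, it therefore meets $v+U$ in a finite set when $U$ is generic of codimension $e-1$. Choose $\rho\le1/n$ so that $\Delta_1$ has no zero on $Y(v,U,\rho)$. Since $B_t$ is closed, $|\Delta_1|$ has a positive lower bound on $Y(v',U,\rho)$, uniformly for $v'$ near $v$. The claim follows by compactness of $B_t\cap\{|v|\le n+q\}$. Lemma \ref{liouville} now gives $\eta(t,n)\ge n^{-M}$ for integer $t,n$ with $|t|\le n$.

Write $g=\sum g_\beta\Delta_\beta(t,\cdot)$ and set $f(w,u)=g_1(w)+\sum_{\beta\ge2}g_\beta(w)u_\beta$, so that $g=\Delta_1f$ on $B_t$. The point $v\in B_t$ above the given $w$ has $|v|\le n+q$. By \eqref{maxp}, $|f(v)|\le\eta(t,n)\inv\sup_{|w'-w|\le1/n}|g(w')|$, as required.
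\end{proof}

\subsection{Interpolation on finite sets}\label{sub_int}

\begin{lemma}\label{cramer}
Let $\Phi_i(t,w_i)$, $i=1,\dots,r$, be polynomial maps with values in $\bC^d$ and coefficients in $\bk$. There is $M$ with the following property. Let $t\in\bZ^h$ and $|t|,|w_1|,\dots,|w_r|\le n$. Let $p$ be a polynomial such that, for each $i$, $|p\circ\Phi_i(t,\cdot)|\le1$ on the complex ball of centre $w_i$ and radius $1/n$. Then $p$ agrees at the points $\Phi_i(t,w_i)$ with a polynomial of degree less than $r$ in each variable, whose coefficients are bounded by $n^M$.
\end{lemma}

\begin{proof}
Passing to a subfamily, we may assume that the $r$ points are distinct. For a polynomial $f$ on $\bC^d$, consider the column $E_f(w')=\big(f(\Phi_i(t,w_i'))\big)_{i\le r}$, where $w'=(w'_1,\dots,w'_r)$. Write $E_\alpha$ when $f=\xi^\alpha$ with $\alpha\in\{0,\dots,r-1\}^d$. Let $\Delta_\beta(t,w')$ be the $r\times r$ determinants formed with the $E_\alpha$, where $\beta$ runs over the sets of $r$ such indices.

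Divide $p$ by the $d$ monic polynomials $\prod_i\big(\xi_j-\Phi_{i,j}(t,w'_i)\big)$, $j=1,\dots,d$. This shows that $E_p$ is a combination of the $E_\alpha$ with coefficients in $\bC[w']$. Hence, if one column of some $\Delta_\beta$ is replaced by $E_p$, the resulting determinant $g$ lies in the ideal generated by all the $\Delta_\beta(t,\cdot)$. Moreover $|g|\le n^C$ within distance $1/n$ of $w=(w_1,\dots,w_r)$.

Since the points are distinct, the $E_\alpha(w)$ span $\bC^r$. Choose $\beta$ with $|\Delta_\beta(t,w)|$ maximal. By Cramer's rule $E_p(w)=\sum_{\alpha\in\beta}c_\alpha E_\alpha(w)$, where each $c_\alpha$ is $g(w)/\Delta_\beta(t,w)$ for a determinant $g$ as above. Lemma \ref{division}, with $rn$ in place of $n$, gives $|c_\alpha|\le n^M$.
\end{proof}

Given a fan $\Gamma$, a set $J\subseteq\{1,\dots,b\}$ and natural numbers $m=(m_j)_{j\notin J}$, we define the {\it sheet}
$$
\sigma_{J,m}\big(x,(y_j)_{j\in J}\big)=(x,y),\qquad\text{where } y_j=m_j\eps_j(x)\ \text{ for }j\notin J.
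$$

\begin{lemma}\label{sheets}
For every fan $\Gamma$ there is $c_1$ with the following property. Let $2\le R\le n$, and let $P$ be a polynomial of degree at most $n$ with $|P|\le1$ on $\Gamma\cap[-2R,2R]^{a+b}$. Then every $z^0\in\Gamma$ with $|z^0|\le R$ can be written as $\sigma_{J,m}(w^0)$, where $|m|\le n^{c_1}$ and $|P\circ\sigma_{J,m}|\le6$ on the complex ball of centre $w^0$ and radius $n^{-c_1}$.
\end{lemma}

\begin{proof}
We use the classical Markov inequality: if $f$ has degree at most $n'$ and $I$ is a real cube of side $\delta$, then
\begin{equation}\label{cube}
\sup_I|\de_jf|\le2n'^2\delta\inv\sup_I|f|.
\end{equation}
By Taylor's formula it follows that $|f|\le3\sup_I|f|$ at the complex points whose $\ell^1$-distance from $I$ is at most $\delta/(2n'^2)$.

Let $z^0=(x^0,y^0)$, $\tau=1/(2(b+1)n^2)$ and $J=\{j:\eps_j(x^0)\le\tau/2\}$. For $j\notin J$ put $m_j=y^0_j/\eps_j(x^0)\le2R/\tau$. Let $w^0=(x^0,(y^0_j)_{j\in J})$. Choose $\delta=n^{-C}$ so that $|\eps_j(x)-\eps_j(x^0)|\le\tau/2$ for all $j$ when $|x-x^0|_\infty\le\delta$.

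Fix such a real $x$. Then $m_j\eps_j(x)\le2R$ for $j\notin J$, and $\eps_j(x)\le\tau$ for $j\in J$. So every point of $[0,R]^J$ is within $\tau$, in each coordinate, of a point $y_J\in[0,R]^J$ with $\sigma_{J,m}(x,y_J)\in\Gamma\cap[-2R,2R]^{a+b}$. If $S$ is the maximum of $|P\circ\sigma_{J,m}(x,\cdot)|$ on $[0,R]^J$, then \eqref{cube} gives $S\le1+b\tau n^2S$, whence $S\le2$.

Thus $P\circ\sigma_{J,m}$, which has degree at most $Cn$, is bounded by 2 on a real cube of side $\delta$ containing $w^0$. The remark after \eqref{cube} concludes the proof.
\end{proof}

\begin{proposition}\label{finite}
Let $Z$ be admissible. There is $c_0\ge1$ and, for every $r$, there is $M$ with the following property. Let $2\le R\le n$, $\deg p\le n$ and $|p|\le1$ on $Z(R^{c_0})$. On any set of at most $r$ points of $Z(3R)$, $p$ agrees with a polynomial of degree less than $r$ in each variable, whose coefficients are bounded by $n^M$.
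\end{proposition}

\begin{proof}
Each of the points is $Q_i(z)$ with $z\in\Gamma_i$ and $|z|\le R'=(2+3R)^c$. Choose $c_0$ so that $|Q_i|\le R^{c_0}$ wherever all coordinates are bounded by $2R'$. Apply Lemma \ref{sheets} to $p\circ Q_i$ at $z$, with $R'$ in place of $R$ and a fixed power of $n$ in place of $n$. Then apply Lemma \ref{cramer}, with a higher fixed power of $n$, to $p/6$ and the resulting maps $Q_i\circ\sigma_{J,m}$, the parameter $t$ being the list of all the vectors $m$. There are only finitely many possible lists of pairs $(i,J)$, so one exponent $M$ serves for all of them.
\end{proof}

\subsection{Functions vanishing on an admissible set}\label{sub_chev}

The next lemma is a Chevalley estimate which is uniform over arbitrary families of curves of bounded degree. In it, a {\it curve} is a polynomial map $\gamma(\tau)$ from the line to $d$-space, of degree at most $D$, with $\gamma(0)=0$.

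\begin{lemma}\label{chevalley}
Given $d,D,k$, there is $l$ with the following property. For every polynomial $g$ on $\bC^d$ there is a convergent power series $g'$, with the same $k$-jet as $g$ at $0$, such that $g'\circ\gamma=0$ for every curve $\gamma$ satisfying $g\circ\gamma=O(\tau^l)$.
\end{lemma}

\begin{proof}
Suppose that for each $l$ there is a counterexample $g_l$. Let $\bK$ be the ultrapower of $\bC$ along a nonprincipal ultrafilter on the indices $l$. It is an algebraically closed field of characteristic 0. The coefficients of the $g_l$ define a formal series $g\in\bK[[\xi]]$. The curves $\gamma$ over $\bK$ with $g\circ\gamma=0$ form an algebraic set $W\subseteq\bK^{dD}$.

{\it Step 1.} We show that the ideal
$$
\cI=\{f\in\bK[[\xi]]:f\circ\gamma=0\text{ for all }\gamma\in W\}
$$
is generated by elements of the ring $\bK\lan\xi\ran$ of algebraic power series (compare \cite{CPR}). Since $\bK[[\xi]]$ is flat over $\bK\lan\xi\ran$, extension of ideals commutes with finite intersections. So in this step we may replace $W$ by one of its irreducible components. Then $\cI$ is the kernel of the substitution $\bK[[\xi]]\to\bK(W)[[\tau]]$ of the generic curve of $W$, and is therefore prime.

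Let $Y$ be the Zariski closure of the image of the map $(\gamma,\tau)\mapsto\gamma(\tau)$ on $W\times\bK$, and let $\rho=\dim Y$. This map has generic rank $\rho$. For $f\in\cI$, differentiate the identity $f\circ\gamma=0$ in $\tau$ and along $W$. We find that the gradients of the elements of $\cI$ have rank at most $d-\rho$ modulo $\cI$. By the Jacobian criterion for power series rings \cite[\S30]{Mat}, $\cI$ has height at most $d-\rho$.

On the other hand, the prime ideal $\fp=\cI\cap\bK\lan\xi\ran$ contains the ideal of $Y$, so its height is at least $d-\rho$. The ideal $\fp\bK[[\xi]]\subseteq\cI$ has the same height as $\fp$, and it is prime by Artin's approximation theorem \cite{Ar}. Hence $\cI=\fp\bK[[\xi]]$.

{\it Step 2.} We can now write $g=\sum c_jf_j$ with $f_j\in\cI$ algebraic. Truncating the $c_j$, we get an algebraic series $g'\in\cI$ with the same $k$-jet as $g$. The ring $\bK\lan\xi\ran$ is the henselisation of $\bK[\xi]$ at 0. Hence $g'=u(\xi,y(\xi))$, where $u$ is a polynomial and $y=(y_1,\dots,y_s)$ is the solution, vanishing at 0, of a system of $s$ polynomial equations $E(\xi,y)=0$ with $E(0,0)=0$ and $\det\de_yE(0,0)\ne0$.

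Choose complex polynomials $u_l,E_l$ of the same degrees which represent $u,E$. For almost all $l$, the implicit function theorem gives a convergent series $g'_l=u_l(\xi,y_l(\xi))$. Its Taylor coefficients are universal polynomials in the coefficients of $u_l,E_l$ and in $1/\det\de_yE_l(0,0)$, so they represent those of $g'$. Thus $g'_l$ and $g_l$ have the same $k$-jet for almost all $l$. As $g_l$ is a counterexample, there is a curve $\gamma_l$ with $g_l\circ\gamma_l=O(\tau^l)$ and $g'_l\circ\gamma_l\ne0$.

The order of vanishing of $g'_l\circ\gamma_l$, if positive, is the multiplicity of the origin as an isolated solution of the $s+1$ equations $E_l(\gamma_l(\tau),y)=0$, $u_l(\gamma_l(\tau),y)=0$ in the unknowns $(\tau,y)$. By B\'ezout's inequality it is bounded independently of $l$. So the curve $\gamma$ over $\bK$ defined by the $\gamma_l$ satisfies $g'\circ\gamma\ne0$. But $g\circ\gamma=0$, that is $\gamma\in W$, and this contradicts $g'\in\cI$.
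\end{proof}

\begin{proposition}\label{ideal}
Let $Z$ be admissible. For every $k$ there is $l\ge k$ such that each $f\in C^l(\bR^d)$ vanishing on $Z$ is a limit, in the $C^k$-norm on compact sets, of $C^\infty$-functions vanishing on $Z$.
\end{proposition}

\begin{proof}
Let $D$ bound the degrees of the maps $Q_i\circ\sigma_{J,m}$; it can be chosen independently of $m$. Take $l\ge k$ as in Lemma \ref{chevalley}.

Whitney's spectral theorem \cite[Ch.~II]{Mal} states that a function lies in a closed ideal of $C^k(\bR^d)$ as soon as its $k$-jet at each point is the jet of an element of the ideal. The $C^k$-closure of the smooth functions vanishing on $Z$ is such an ideal. So it is enough to find, for each $\xi_0\in Z$, a real-analytic germ $g'$ at $\xi_0$ which vanishes on $Z$ and has the same $k$-jet as $f$. Let $g$ be the Taylor polynomial of degree $l$ of $f$ at $\xi_0$, and let $g'$ be given by Lemma \ref{chevalley}, with the origin moved to $\xi_0$.

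Consider any $z^0=(x^0,y^0)\in\Gamma_i$ with $Q_i(z^0)=\xi_0$. Put $J=\{j:\eps_j(x^0)=0\}$ and $m_j=y_j^0/\eps_j(x^0)$ for $j\notin J$. Write $z^0=\sigma_{J,m}(w^0)$ and $\Phi=Q_i\circ\sigma_{J,m}$. For $j\notin J$ the function $y_j/\eps_j(x)$ is continuous and integer-valued on $\Gamma_i$ near $z^0$. Hence, near $z^0$, the fan $\Gamma_i$ is contained in the image of $\sigma_{J,m}$.

For $j\in J$ we have $\eps_j(x)=O(|x-x^0|^2)$. So, if the $y$-components of a real vector $v$ are positive, there are points $w_\tau=w^0+\tau v+O(\tau^2)$, $\tau\downarrow0$, with $\sigma_{J,m}(w_\tau)\in\Gamma_i$. Since $f$ vanishes on $Z$, we get $g\circ\Phi(w_\tau)=o(\tau^l)$. These vectors $v$ form an open set, so the lowest nonzero homogeneous part of $g\circ\Phi$ at $w^0$ cannot have degree $\le l$. Therefore $g=O(\tau^l)$ on all the curves $\tau\mapsto\Phi(w^0+\tau v)$, with $v$ arbitrary, and so $g'\circ\Phi=0$ near $w^0$. Thus $g'\circ Q_i$ vanishes on a neighbourhood of $z^0$ in $\Gamma_i$.

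By Definition \ref{def_adm}, any sequence in $Z$ tending to $\xi_0$ has a subsequence of the form $Q_i(z_j)$, where $z_j\in\Gamma_i$ converges to such a point $z^0$. Hence $g'$ vanishes on $Z$ near $\xi_0$.
\end{proof}

\subsection{Proof of Theorem \ref{markov}}

The finiteness principle \cite[Theorem A]{Fe} implies the following. For given $l,d$ there are $r,C$ such that, if a function on a set $Y\subset\bR^d$ agrees on every subset of at most $r$ points with a function of $C^{l+1}(\bR^d)$-norm at most 1, then it agrees on all of $Y$ with a function of $C^l(\bR^d)$-norm at most $C$.

Given $k$, take $l$ from Proposition \ref{ideal}, then $r$ as above, and $c_0$ from Proposition \ref{finite}. Suppose that $|p|\le1$ on $Z(R^{c_0})$. Cut off at scale $R$, the interpolating polynomials of Proposition \ref{finite} have $C^{l+1}$-norm at most a fixed power of $n$. Hence there is $g\in C^l(\bR^d)$ with $g=p$ on $Z(3R)$ and $\|g\|_{C^l}\le n^M$.

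Let $\chi$ be smooth, equal to 1 for $|\xi|\le2R$ and supported in $\{|\xi|\le3R\}$. Then $f=\chi(g-p)$ vanishes on $Z$. By Proposition \ref{ideal} there is a smooth $f'$, vanishing on $Z$, such that $f'-f$ has $C^k$-norm at most 1 on $\{|\xi|\le2R\}$. The smooth function $p+f'$ equals $p$ on $Z$, and equals $g+(f'-f)$ on this ball. A last cut-off at scale $R$ gives $\|p\|_{k,Z(R)}\le n^{M'}$. \qed

\section{The estimate (E) on semidirect products}\label{sec_semi}

This section is devoted to the following special case.

\begin{proposition}\label{core}
Let $L$ be a compact connected Lie group acting by automorphisms on a simply connected nilpotent Lie group $N$ of step at most two, and let $K\subseteq L$ be a closed connected subgroup. If $(L\ltimes N,K)$ is a Gelfand pair, then it satisfies {\rm(E)}.
\end{proposition}

The structure constants of $\fn$ need not be algebraic, and the natural parameters of its representations need not fill a vector space. We avoid both difficulties in Sections \ref{sub_free} and \ref{sub_models} by lifting to a free two-step group. In Section \ref{sub_eig} we map $\Sigma$ into an admissible set, and in Section \ref{sub_core} we apply Theorem \ref{markov}.

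\subsection{Lifting to the free group}\label{sub_free}

We say that a compact group of real matrices is {\it defined over $\bk$} if it is a semialgebraic set defined over $\bk$. Its ideal and its Lie algebra are then defined over $\bk$ too. The following fact is standard.

\begin{lemma}\label{rigid}
If the compact group $H_0$ is defined over $\bk$, then every closed subgroup $H$ has an $H_0$-conjugate defined over $\bk$.
\end{lemma}

\begin{proof}
The group $H$ is the stabiliser of a vector in a finite-dimensional real $H_0$-module $W$, and $W$ has finitely many orbit types \cite{Br}, say $q$. We may take for $W$ a sum of copies of the space of polynomials of degree at most $n$ on $H_0$, which is defined over $\bk$. The $q$-tuples of vectors which represent all orbit types form a nonempty semialgebraic set defined over $\bk$. Since $\bk$ is real closed, this set has a point with coordinates in $\bk$.
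\end{proof}

Put $G=L\ltimes N$. Fix an $L$-invariant inner product on $\fn$, and let $\fv$ be the orthogonal complement of $\fw=[\fn,\fn]$. Realise $L$ as a subgroup of ${\rm O}(\fv)\times{\rm O}_q$ for some $q$, the first projection being the action on $\fv$. By Lemma \ref{rigid}, after choosing orthonormal bases and replacing $K$ by a conjugate, we may assume that $L$ and $K$ are defined over $\bk$.

Let $\tilde\fn=\fv\oplus\Lambda^2\fv$ be the free two-step algebra and $\tilde G=L\ltimes\tilde N$. Then $G$ is a quotient of $\tilde G$. The pair $(\tilde G,K)$ need not be a Gelfand pair.

Take a homogeneous Hilbert basis, with coefficients in $\bk$, of the $K$-invariants in the symmetric algebra of $\tilde\fg$. Symmetrising and multiplying by powers of $i$, we get symmetric elements $\tilde D_1,\dots,\tilde D_{\tilde d}$ of $\fU(\tilde\fg)^K$. By induction on the order, each element of $\fU(\tilde\fg)^K$ of order at most $n$ is a noncommutative polynomial of degree at most $n$ in the $\tilde D_j$. Averaging over $K$, we can therefore fix a linear map $D\mapsto p_D$ from $\fU(\tilde\fg)$ to the polynomials on $\bR^{\tilde d}$, with $\deg p_D\le{\rm ord}\,D$, such that
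\begin{equation}\label{pD}
\lan d\Pi(D)u,u\ran=p_D(\xi)
\end{equation}
whenever $\Pi$ is a unitary representation of $\tilde G$ and $u$ is a smooth $K$-fixed unit vector with $d\Pi(\tilde D_j)u=\xi_ju$ for all $j$.

\subsection{Models for spherical functions}\label{sub_models}

Let $\cR_n$ be the space of right-$K$-invariant functions on $L$ which are polynomials of degree at most $n$ in the matrix entries, and let $\cR=\bigcup_n\cR_n$.

Consider a closed subgroup $H\subseteq L$ and a finite-dimensional unitary $H$-module $V$. Let $\cF$ be the Fock space completion of the symmetric algebra $S(V)$. For $z\in V$, let $a^*(z)$ be multiplication by $z$ and $a(z)$ its adjoint. Let $\cX$ be the real vector space of pairs $s=(\omega,A)$, where $\omega\in\fv$ is $H$-fixed and $A:\fv\to V$ is $\bR$-linear and $H$-equivariant. The operators
$$
d\pi_s(v)=i\lan\omega,v\ran+a^*(Av)-a(Av),\qquad v\in\fv,
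$$
have the scalar commutators $2i\,{\rm Im}\lan Av,Av'\ran$ and generate a unitary representation $\pi_s$ of $\tilde N$ on $\cF$. The induced representation $\Pi_s$ of $\tilde G$ acts on $L^2(L;\cF)$ by
$$
\Pi_s(\ell')u(\ell)=u(\ell\ell')\quad(\ell'\in L),\qquad
\Pi_s(x)u(\ell)=\pi_s(\ell\cdot x)u(\ell)\quad(x\in\tilde N).
$$
It commutes with the action $(h\cdot u)(\ell)=h\cdot u(h\inv\ell)$ of $H$. The algebra
$$
\cA=\cR\otimes S(V)
$$
consists of smooth vectors, is dense in the space of $K$-fixed vectors, and is preserved by $d\Pi_s\big(\fU(\tilde\fg)^K\big)$. It is an integral domain because $L$ is connected.

We call $(H,V)$ a {\it model} if $H$ is connected and $\cA$ is multiplicity-free under $H$. A model is {\it algebraic} if the graph of the representation, a subgroup of $L\times{\rm U}(V)$, is defined over $\bk$. In that case highest weights refer to a Borel subalgebra defined over $\overline\bQ$.

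\begin{lemma}\label{models}
There is a finite family of algebraic models such that every bounded spherical function of $(G,K)$, lifted to $\tilde G$, equals $\lan\Pi_s(\cdot)u,u\ran$ for one of these models, some $s\in\cX$ and some unit highest weight vector $u\in\cA$.
\end{lemma}

\begin{proof}
A bounded spherical function is the coefficient of the $K$-fixed vector in an irreducible unitary representation of $G$. This representation lies over the $L$-orbit of an irreducible representation $\pi$ of $N$.

By the Stone--von Neumann theorem, the classes of such $\pi$ correspond bijectively to the pairs $(\zeta,\omega)$ with $\zeta\in\fw$ and $\omega\in\ker J_\zeta$, where $\lan J_\zeta v,v'\ran=\lan\zeta,[v,v']\ran$ on $\fv$. The stabiliser $H'\subseteq L$ of the class of $\pi$ is that of $\omega+\zeta\in\fn$. Let $V=(\ker J_\zeta)^\perp$ with the complex structure $\pm J_\zeta|J_\zeta|\inv$, and let $A=(|J_\zeta|/2)^{1/2}$. The sign is chosen so that $2\,{\rm Im}\lan Av,Av'\ran=\lan\zeta,[v,v']\ran$. Then $V$ is a unitary $H'$-module, $A$ is equivariant, and $\pi$ lifts to $\pi_s$ with $s=(\omega,A)$.

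By Mackey's theory, $\Pi_s=\bigoplus_{\tau\in\widehat{H'}}\tau\otimes\Pi^\tau$ under $H'\times G$, where the $\Pi^\tau$ are the irreducible representations of $G$ lying over the orbit of $\pi$. Since $(G,K)$ is a Gelfand pair, $\dim(\Pi^\tau)^K\le1$. So $\cA=\bigoplus_\tau\tau\otimes(\Pi^\tau)^K$ is multiplicity-free under $H'$. The given spherical function is the coefficient of any unit vector in one of these summands, and we may take a highest weight vector for the identity component $H$ of $H'$.

By Frobenius reciprocity, the multiplicities of $H$ in $\cA$ are at most $[H':H]$. If $u,u'$ were independent highest weight vectors of the same weight, then for every $n$ the $n+1$ vectors $u^ju'^{\,n-j}$ would be such too, since $\cA$ is a domain. Hence $(H,V)$ is a model.

Finally, $L$ has finitely many orbit types in $\fn$, and $V$ is isomorphic to a submodule of $\fv\otimes\bC$. So finitely many models occur up to conjugation in $L\times{\rm U}(V)$. Conjugate models give equivalent representations $\Pi_s$, and by Lemma \ref{rigid} each model has an algebraic conjugate.
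\end{proof}

\subsection{Parametrisation of the eigenvalues}\label{sub_eig}

Fix an algebraic model. Decompose $V=V_1\oplus\dots\oplus V_\nu$ into orthogonal irreducible submodules defined over $\overline\bQ$, and write $A=(A_1,\dots,A_\nu)$ accordingly. We use linear coordinates defined over $\bk$ for $\omega$ and for each $A_i$, and $\|A_i\|$ is the Hilbert--Schmidt norm. For $\mathbf n=(n_0,\dots,n_\nu)\in\bN^{1+\nu}$ let
$$
\cA_{\mathbf n}=\cR_{n_0}\otimes S^{n_1}(V_1)\otimes\dots\otimes S^{n_\nu}(V_\nu).
$$
The external direct sum of the $\cA_{\mathbf n}$ is a graded algebra. It is finitely generated, being the algebra of $K$-invariants of a finitely generated one. So the subalgebra spanned by its highest weight vectors is finitely generated as well \cite[Theorem 9.4]{Gr}. We choose as generators highest weight vectors $h_1,\dots,h_b$, defined over $\overline\bQ$, with $h_j$ homogeneous of degree $(n_{0j},\dots,n_{\nu j})\ne0$. For $m\in\bN^b$ we regard $h^m=\prod h_j^{m_j}$ as an element of $\cA$, and put
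$$
n_i(m)=\sum_jn_{ij}m_j,\qquad
\Lambda(s,m)=1+n_0(m)+|\omega|^2+\sum_{i=1}^\nu\|A_i\|^2\big(1+n_i(m)\big).
$$

\begin{lemma}\label{eigen}\
\begin{enumerate}
\item[\rm(i)] There is a polynomial map $P$, with coefficients in $\bk$, such that $d\Pi_s(\tilde D_j)h^m=P_j(s,m)h^m$ for all $j$, $s\in\cX$ and $m\in\bN^b$.
\item[\rm(ii)] If the unit vectors $Y_1,\dots,Y_l$ all lie in $\fl$, or all lie in $\tilde\fn$, then
$$
\|d\Pi_s(Y_1\cdots Y_l)h^m\|\le\big(C\Lambda(s,m)\big)^l\sqrt{l!}\,\|h^m\|.
$$
Consequently $|P(s,m)|\le C\Lambda(s,m)^C$.
\item[\rm(iii)] Every highest weight vector in $\cA$ is a multiple of some $h^m$ such that $\Lambda(s,m)\le C(1+|P(s,m)|)^2$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By multiplicity one, $h^m$ is an eigenvector of $d\Pi_s(\tilde D_j)$, and the eigenvalue is real by symmetry. View $\cA$ as an algebra of functions on $L\times V^*$. Then $d\Pi_s(\tilde D_j)$ is a differential operator depending polynomially on $s$. Evaluate $d\Pi_s(\tilde D_j)h^m/h^m$ at a point where no generator vanishes. By Leibniz's rule the result is a polynomial in $(s,m)$. If $s$ has integer coordinates, the operator and $h^m$ are defined over $\overline\bQ$, so the eigenvalue is algebraic. Hence the coefficients of $P$ lie in $\bk$.

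(ii) A unit vector of $\fl$ acts on the polynomials of degree at most $n_0$ on $L$ as a skew-adjoint operator whose eigenvalues are $O(n_0)$. This settles the first case. For the second, we argue at each $\ell\in L$ separately. A unit vector of $\Lambda^2\fv$ acts by a scalar which is $O(\Lambda)$. For $z\in V_i$, the operators $a(z)$ and $a^*(z)$ have norm at most $|z|\sqrt{n_i+q+1}$ on the elements of degree at most $n_i+q$ in $V_i$. Since $\|A_i\|^2(n_i+q+1)\le\Lambda(q+1)$, the inequality follows by induction on $l$. The bound on $P$ follows by writing $\tilde D_j$ as an element of $\fU(\fl)\fU(\tilde\fn)$ and using the Cauchy--Schwarz inequality.

(iii) Let $u$ be a unit highest weight vector. By multiplicity one, it is homogeneous of some degree $n_i$ in each $V_i$, and it is an eigenvector of the Casimir operator $\Delta_\fl$ of $L$, with eigenvalue $\kappa\ge0$. An irreducible representation of $L$ with this eigenvalue has highest weight of length at most $\sqrt\kappa$. This weight is a sum of $O(\sqrt\kappa)$ elements of a fixed finite set of dominant weights, so the matrix coefficients are polynomials of degree $O(\sqrt\kappa)$. Hence $u\in\cA_{\mathbf n}$ with $n_0\le C(1+\kappa)$. Then $u$ is a combination of monomials $h^m$ of degree $\mathbf n$ and of the same weight as $u$, so it is a multiple of one of them.

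Let $\Delta_\fv=-\sum e_q^2$, where $(e_q)$ is an orthonormal basis of $\fv$. This element is $L$-invariant. The vectors $u$, $a^*(A_ie_q)u$, $a(A_ie_q)u$, $1\le i\le\nu$, are orthogonal to one another. By Schur's lemma, $\sum_q\lan\,\cdot\,,A_ie_q\ran A_ie_q$ is the scalar $\|A_i\|^2/\dim V_i$ on $V_i$. Therefore
$$
\lan d\Pi_s(\Delta_\fv)u,u\ran=|\omega|^2+\sum_{i=1}^\nu\|A_i\|^2\Big(1+\frac{2n_i}{\dim V_i}\Big).
$$
So $\Lambda(s,m)\le C\lan d\Pi_s(1+\Delta_\fl+\Delta_\fv)u,u\ran$, and we conclude by \eqref{pD}.
\end{proof}

Let $Z_0\subset\bR^{\tilde d}$ be the set of all points $P(s,m)$, with $s\in\cX$ and $m\in\bN^b$, for all the models of Lemma \ref{models}.

\begin{lemma}\label{adm}
The closure $Z$ of $Z_0$ is admissible.
\end{lemma}

\begin{proof}
We attach a fan to each model and each numbering of its components $V_1,\dots,V_\nu$. The variables are $x=(\omega,B_1,\dots,B_\nu,t_1,\dots,t_\nu)\in\cX\times\bR^\nu$ and $y\in\bR^b$. Put $\theta_0=1$ and $\theta_i=t_1\cdots t_i$. Let $i(j)$ be the least $i\ge0$ with $n_{ij}>0$, and let $\Gamma$ be the fan defined by $\eps_j=\theta_{i(j)}^2$. Where all $t_i\ne0$, set
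\begin{equation}\label{subst}
Q(x,y)=P(s,m),\qquad s=(\omega,\theta_1B_1,\dots,\theta_\nu B_\nu),\qquad m_j=y_j/\eps_j .
\end{equation}

A priori $Q$ may contain negative powers of the $t_i$. We show that it does not. Let $e=\deg P$, and suppose that $|\omega|,\|B_i\|\le1$, $0<|t_i|\le1$ and $y_j\in\eps_j\bN\cap[0,2e+1]$. If $n_{ij}>0$, then $\theta_i^2\le\eps_j$. Hence $\theta_i^2n_i(m)\le C$ for $0\le i\le\nu$, so $\Lambda(s,m)\le C$. By Lemma \ref{eigen}(ii), $|Q|\le C$. Now each of the intervals $[0,1],[2,3],\dots,[2e,2e+1]$ meets $\eps_j\bN$. By Lagrange interpolation, the coefficients of $Q$, as a polynomial in $y$, are bounded on the above set of $x$. So they contain no negative powers, and $Q$ is a polynomial map with coefficients in $\bk$.

The points of $\Gamma$ with all $t_i\ne0$ are dense in $\Gamma$ and are mapped into $Z_0$. Thus $Q(\Gamma)\subseteq Z$.

Conversely, let $\xi=P(s,m)\in Z_0$, with $m$ chosen as in Lemma \ref{eigen}(iii). Number the components so that $n_1(m)\le\dots\le n_\nu(m)$, and take $\theta_i=(1+n_i(m))^{-1/2}$ for $i\ge1$. Then \eqref{subst} determines a point $z=(x,y)\in\Gamma$ with $Q(z)=\xi$. It satisfies $0<t_i\le1$ and $|\omega|^2,\|B_i\|^2\le\Lambda$. Since $m_j\le n_{i(j)}(m)$, we also have $y_j\le1$ if $i(j)\ge1$, and $y_j\le\Lambda$ if $i(j)=0$. So $|z|\le C(1+|\xi|)^2$. The fans are closed and finite in number, so every $\xi\in Z$ has a preimage with the same bound.
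\end{proof}

\subsection{Proof of Proposition \ref{core}}\label{sub_core}

The image of $\tilde D_j$ in $\bD(G/K)$ is symmetric, so it equals $T_j(\cD)$ for a real polynomial $T_j$. By Lemmas \ref{models} and \ref{eigen}, the map $T=(T_j)$ sends $\Sigma$ into $Z_0$. Hence it sends $\Sigma(R)$ into $Z(R_1)$, where $R_1\ge R$ is a fixed power of $R$.

Let $\mu$ be supported in $\{|x|\le R\}$, with $\|\mu\|\le1$. Since $L$ is compact and connected and $N$ has step at most two, each $x$ in this ball can be written as $\exp X\exp Y\cdot o$ with $X\in\fl$, $Y\in\tilde\fn$ and $|X|+|Y|\le CR^2$. We choose $X,Y$ as Borel functions of $x$. With the notation of \eqref{pD}, put
$$
p_n=\sum_{i,j<n}\frac1{i!\,j!}\int p_{X^iY^j}\,d\mu(x).
$$
This is a polynomial of degree at most $2n$.

Let $c_0$ be given by Theorem \ref{markov} for $Z$. Let $\xi=P(s,m)\in Z_0$, with $|\xi|\le R_1^{c_0}+1$ and $m$ as in Lemma \ref{eigen}(iii), and let $u=h^m/\|h^m\|$. Then $\Lambda(s,m)\le R^C$. Taylor's formula and Lemma \ref{eigen}(ii) give
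$$
\Big\|\Pi_s(\exp Y)u-\sum_{j<n}\frac{d\Pi_s(Y)^ju}{j!}\Big\|\le\frac{\|d\Pi_s(Y)^nu\|}{n!}\le\frac{R^{Cn}}{\sqrt{n!}}\le8^{-n}
$$
for $n\ge n_*$, where $n_*\ge R_1$ is an integer bounded by a fixed power of $R$. The same holds with $-X$ in place of $Y$. Taking the inner product of the two expansions and using \eqref{pD}, we obtain
\begin{equation}\label{approx}
\Big|p_n(\xi)-\int\lan\Pi_s(\exp X\exp Y)u,u\ran\,d\mu(x)\Big|\le2^{-n},\qquad n\ge n_*.
\end{equation}
The integral has modulus at most 1. By continuity,
$$
|p_{n_*}|\le2,\qquad|p_{n+1}-p_n|\le2^{1-n}\quad(n\ge n_*)\qquad\text{on }Z(R_1^{c_0}).
$$
Theorem \ref{markov} now yields, for every $k$,
$$
\|p_{n_*}\|_{k,Z(R_1)}\le2(2n_*)^M,\qquad\|p_{n+1}-p_n\|_{k,Z(R_1)}\le2^{1-n}(2n+2)^M .
$$
So $p_n$ converges in $\cS(Z(R_1))$ to a function $f$ with $\|f\|_{k,Z(R_1)}\le R^{M'}$. By \eqref{approx} and Lemma \ref{models}, $\hat\mu=f\circ T$ on $\Sigma(R)$. The estimate (E) follows from \eqref{comp}. \qed

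\section{Hereditarity of (E) and the main theorem}\label{sec_red}

Two reductions lead from a general pair to Proposition \ref{core}. The first one disposes of disconnected groups, and the second uses Vinberg's structure theorem.

\subsection{Finite extensions}

Let $G^0$ and $K^0$ be the identity components of $G$ and $K$. The use of G.~Schwarz's theorem in the next proof follows the treatment of normal extensions in \cite{ADR2,FRY1}.

\begin{proposition}\label{finite_ext}
If $(G,K)$ is a Gelfand pair, so is $(G^0,K^0)$. If the latter satisfies {\rm(E)}, so does the former.
\end{proposition}

\begin{proof}
The space $G^0/K^0$ is a finite covering of $G/K$, on which $K$ acts by conjugation. The finite group $W=K/K^0$ acts on $\bD^0=\bD(G^0/K^0)$, with algebra of invariants $\bD=\bD(G/K)$. The symbol algebra ${\rm gr}\,\bD^0$ is a finitely generated commutative domain, finite over ${\rm gr}\,\bD=({\rm gr}\,\bD^0)^W$.

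The first assertion is known, and we recall a proof. A nonzero derivation of $\bD^0$ raises orders by a bounded amount, by finite generation, so its leading part is a nonzero derivation of ${\rm gr}\,\bD^0$. The latter cannot vanish on ${\rm gr}\,\bD$, over which ${\rm gr}\,\bD^0$ is algebraic. So every derivation of $\bD^0$ which vanishes on $\bD$ is zero. Apply this to ${\rm ad}\,D$, first for $D\in\bD$ and then for $D\in\bD^0$. It follows that $\bD^0$ is commutative.

Choose for $\cD^0$ a basis of a real $W$-invariant space of symmetric operators generating $\bD^0$, orthonormal for a $W$-invariant inner product. Then $W$ acts orthogonally on $\bR^{d_0}$ and preserves the spectrum $\Sigma^0$. If $\rho$ is a real homogeneous Hilbert basis for this action, we may take $\cD=\rho(\cD^0)$.

Let $\ph$ be a bounded spherical function of $(G,K)$, lifted to $G^0/K^0$. The space $\bD^0\ph$ is finite-dimensional, since $\bD^0$ is a finite $\bD$-module. Its elements are bounded, since $\ph=\ph*f$ for some $f\in C_c^\infty(G)$. It contains a joint eigenfunction of $\bD^0$, hence a bounded spherical function $\ph^0_\xi$ of $(G^0,K^0)$. Comparing Taylor series at $o$, we get
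\begin{equation}\label{average}
\ph=\ph_{\rho(\xi)}=\frac1{|W|}\sum_{w\in W}\ph^0_{w\xi}.
\end{equation}

A measure $\mu$ supported in $\{|x|\le R\}$ lifts, by a Borel section, to a measure $\mu^0$ of the same norm supported in the ball of radius $R$ of $G^0/K^0$. The condition $|\rho(\xi)|\le R$ implies $|\xi|\le R^C$. Apply (E) to $\mu^0$ on $\Sigma^0(R^C)$ and average over $W$. For any given $k'$, we obtain $g^0\in\cS(\bR^{d_0})^W$ with $\|g^0\|_{k'}\le R^M\|\mu\|$, such that $g^0(\xi)=\hat\mu(\rho(\xi))$ for all $\xi$ as in \eqref{average} with $|\rho(\xi)|\le R$.

The map $g\mapsto g\circ\rho$ is a continuous surjection of $\cS(\bR^d)$ onto $\cS(\bR^{d_0})^W$ \cite{Schw,ADR2}, so it is open. Hence, if $k'$ is large enough in terms of $k$, then $g^0=g\circ\rho$ with $\|g\|_k\le C\|g^0\|_{k'}$. This $g$ extends $\hat\mu$ from $\Sigma(R)$.
\end{proof}

\begin{remark}\label{rem_disc}
The same construction, with $K\cap G^0$ in place of $K^0$, derives \eqref{hul} for disconnected $G$ from the connected case. For $g\in\cS(\bR^d)$, the function $g\circ\rho$ is the transform of a Schwartz function on $G^0/(K\cap G^0)=G/K$, depending continuously on $g$. That function is $K$-invariant because $g\circ\rho$ is $W$-invariant, and by \eqref{average} its transform for $(G,K)$ is $g_{|\Sigma}$.
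\end{remark}

\subsection{Connected pairs}

We use the following part of Vinberg's structure theorem \cite[Theorem 5]{V}, \cite[Theorem 13.3.20]{W}. Let $(G,K)$ be a Gelfand pair of connected Lie groups, with $G$ acting effectively on $G/K$. Then $\fg=\fl\ltimes\fn$, where $\fn$ is nilpotent of step at most two, $\fl$ is reductive and contains $\fk$, and $\fl$ and $\fk$ have the same polynomial invariants on $\fn$. In particular, $\fl$ preserves an inner product on $\fn$.

\begin{proposition}\label{connected}
A Gelfand pair of polynomial growth with $G$ and $K$ connected satisfies {\rm(E)}.
\end{proposition}

\begin{proof}
We may divide by the kernel of the action on $G/K$, and then apply Vinberg's theorem. Polynomial growth implies that all operators ${\rm ad}\,X$, $X\in\fg$, have imaginary spectrum \cite{J}. So $[\fl,\fl]$ is a compact semisimple algebra, and $[\fl,\fl]+\fk$ is the Lie algebra of a compact connected subgroup $L_1\supseteq K$ of $G$. Let $\fa$ be a complement of it in $\fl$ which is central in $\fl$, and let $N$ be the simply connected group of $\fn$.

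The group $G_1=(L_1\times\fa)\ltimes N$ covers $G$, and $G_1/K$ covers $G/K$. Since $K$ is connected, $\bD(G_1/K)=\bD(G/K)$. Bounded spherical functions lift to $G_1/K$, and so do measures, without change in the norm or in the radius of the support. It is therefore enough to prove (E) for $(G_1,K)$.

Let $\theta:\fa\to{\rm Aut}(N)$ be the action of $\fa$. The closure of $\theta(\fa)$ is a torus $T$, which commutes with the action of $L_1$. Put
$$
G_2=(T\times L_1\times\fa)\ltimes N,\qquad K_2=T\times K.
$$
Then $G_2/K_2=G_1/K$ and $\bD(G_2/K_2)=\bD(G_1/K)^T$. An element $X\in\fa$ is $K$-fixed, so it defines an element of the commutative algebra $\bD(G_1/K)$. Hence $\theta(X)$, which acts on this algebra as $e^{{\rm ad}X}$, acts trivially, and by continuity so does $T$.

Thus $(G_1,K)$ and $(G_2,K_2)$ have the same invariant operators. They also have the same spherical functions, since these are determined by their eigenvalues. Finally, $\fa'=\{(\theta(X)\inv,e,X):X\in\fa\}$ is a central vector subgroup of $G_2$, and
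$$
G_2=(T\times L_1)\ltimes(\fa'\times N).
$$
So Proposition \ref{core} applies to $(G_2,K_2)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm_main}
Let $(G,K)$ be a Gelfand pair such that $G$ is a Lie group of polynomial growth and $G/K$ is connected. For every finite system $\cD$ of symmetric generators of $\bD(G/K)$, the spherical transform is an isomorphism of Fr\'echet spaces from $\cS(K\backslash G/K)$ onto $\cS(\Sigma_\cD)$.
\end{theorem}

\begin{proof}
By Propositions \ref{finite_ext} and \ref{connected}, the pair satisfies (E). Proposition \ref{ES} gives the conclusion.
\end{proof}

\section{Application to nilpotent and strong Gelfand pairs}\label{sec_app}

Taking $G=K\ltimes N$, we obtain the conjecture of \cite{FR,FRY1}.

\begin{corollary}
Every nilpotent Gelfand pair $(N,K)$ has property {\rm(S)}.
\end{corollary}

A pair $(G,K)$ is a strong Gelfand pair when $(K\times G,{\rm diag}\,K)$ is a Gelfand pair. The homogeneous space of the latter is $G$, and its invariant functions are those invariant under conjugation by $K$. Theorem \ref{thm_main} therefore answers the question studied in \cite{ADR3,ADR4,ADR5}.

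\begin{corollary}
Let $(G,K)$ be a strong Gelfand pair with $G$ connected and of polynomial growth. Then the spherical transform is an isomorphism from the space of $K$-central Schwartz functions on $G$ onto $\cS(\Sigma_\cD)$. In particular this holds, for every $n$, for
$$
({\rm SO}_n\ltimes\bR^n,{\rm SO}_n),\qquad({\rm U}_n\ltimes\bC^n,{\rm U}_n),\qquad({\rm U}_n\ltimes H_n,{\rm U}_n),
$$
where $H_n$ is the Heisenberg group.
\end{corollary}

\end{document}
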